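\documentclass[12pt,centertags,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage}
\usepackage[colorlinks=true,linkcolor=cyan,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ddc}{\mathrm{dd^c}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ric}{\mathrm{Ric}}

\title{Factorization of Green currents and\\ Lyapunov exponents of K\"ahler automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be an automorphism of a compact K\"ahler manifold with simple action on cohomology, and let $p$ be the number of positive Lyapunov exponents of its Green measure. We prove that, for every $s\le p$, the sum of the $s$ largest exponents is at least half the logarithm of the dynamical degree of order $s$. These bounds are sharp. We also prove that the Green currents and the Green measure are successive intersections of closed $(1,1)$-currents with H\"older-continuous potentials.
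\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The Lyapunov exponent of the equilibrium measure of a rational map of degree $d\ge2$ on the Riemann sphere is at least $\frac12\log d$. Briend and Duval \cite{BD99} obtained the same bound for all the exponents of an endomorphism of $\Pb^k$, and Guedj \cite{Gu05} bounded the smallest exponent of a rational map with dominant topological degree. De Th\'elin \cite{dT08} then proved a general inequality between entropy, exponents and dynamical degrees, which gives the estimates conjectured by Guedj \cite{Gu10} for the exponents closest to zero.

His inequality applies in particular to the Green measure of an automorphism of a compact K\"ahler manifold, constructed by Cantat \cite{C01} on surfaces and by Dinh and Sibony \cite{DS05,DS10} in any dimension. Much is now known about this measure and about the Green currents that define it. The measure is the only one of maximal entropy \cite{dTD12}, saddle points equidistribute towards it \cite{LZ26}, and the convergence towards the Green currents is exponentially fast even on $\log$-H\"older-continuous test forms \cite{V25}. These results use the gap between the largest dynamical degree and its two neighbours. In this paper we show that all the other dynamical degrees are also reflected in the Green measure, both in its exponents and in its structure. Let us fix the setting.

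\smallskip

Let $f$ be a holomorphic automorphism of a compact K\"ahler manifold $(X,\omega)$ of dimension $k$. For $0\le s\le k$, the \emph{dynamical degree} $d_s$ is the spectral radius of $f^*$ on $H^{s,s}(X,\R)$. We have $d_0=d_k=1$, and $s\mapsto\log d_s$ is concave, see \cite{G90}. Hence the ratios
$$\lambda_s:=d_s/d_{s-1},\qquad 1\le s\le k,$$
form a non-increasing sequence. Xie \cite{X24} calls them the \emph{cohomological Lyapunov exponents} of $f$, and regards $\lambda_s$ as the speed of the $s$-th fastest direction. This reading is exact for a linear automorphism of a complex torus, whose Lyapunov exponents are the numbers $\frac12\log\lambda_s$.

We say that $f$ has \emph{simple action on cohomology} if one degree $d_p$ is strictly larger than all the others, and if $d_p$ is a simple eigenvalue of $f^*$ on $H^{p,p}(X,\R)$ and the only one of maximal modulus. In this case $\lambda_p>1>\lambda_{p+1}$. The map $f$ then has a \emph{Green current} $T_+$ of bidegree $(p,p)$, its inverse has a Green current $T_-$ of bidegree $(k-p,k-p)$, and the \emph{Green measure} is the invariant probability measure $\mu:=T_+\wedge T_-$. Its Lyapunov exponents, repeated according to their complex multiplicity, satisfy
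$$\chi_1\ge\dots\ge\chi_p>0>\chi_{p+1}\ge\dots\ge\chi_k.$$

De Th\'elin's inequality bounds from below the sums of the \emph{smallest} positive exponents. For the largest one it only gives $\chi_1\ge\frac1{2p}\log d_p$, which is weaker than $\chi_1\ge\frac12\log d_1$ as soon as $\lambda_1>\lambda_p$. To our knowledge, no better general bound was available. Our first main result gives the sharp bound for the sums of the \emph{largest} exponents.

\begin{thm}\label{main}
Let $f$ be an automorphism of a compact K\"ahler manifold with simple action on cohomology. The Lyapunov exponents of its Green measure satisfy
\begin{align}
\chi_1+\dots+\chi_s&\ge\tfrac12\log d_s&&\text{for every }1\le s\le p,\label{main+}\\
\chi_{s+1}+\dots+\chi_k&\le-\tfrac12\log d_s&&\text{for every }p\le s\le k-1.\label{main-}
\end{align}
In particular, $\chi_1\ge\frac12\log d_1$ and $\chi_k\le-\frac12\log d_{k-1}$.
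\end{thm}

All these inequalities are equalities on tori. The case $s=p$ is the Margulis--Ruelle inequality, because $\mu$ has entropy $\log d_p$. For $s\ne p$ the number $\log d_s$ is not the entropy of $\mu$, and our proof does not use entropy.

Together with De Th\'elin's bounds, Theorem \ref{main} shows that the defect in the Margulis--Ruelle inequality controls the distance between the Lyapunov spectrum and the cohomological one.

\begin{cor}\label{pinch}
Let $f$ be as in Theorem \ref{main}. For every $1\le j\le p$ we have
$$\left|\chi_j-\tfrac12\log\lambda_j\right|\le\chi_1+\dots+\chi_p-\tfrac12\log d_p,$$
and the analogous inequality holds for the negative exponents. In particular, if $\mu$ is absolutely continuous, then $\chi_j=\frac12\log\lambda_j$ for every $1\le j\le k$.
\end{cor}

The last assertion is the starting point of the Kummer rigidity theorems for surfaces \cite{CD20,FT21} and for hyperk\"ahler manifolds \cite{J21}. In those cases $\lambda_1=\lambda_p$ and $\lambda_{p+1}=\lambda_k$, and it follows from \cite{dT08}.

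\smallskip

Our second main result concerns the Green currents themselves. In higher bidegree their regularity has been expressed through super-potentials \cite{DS10,V25}. We show that they can be built from H\"older-continuous \emph{functions}, one for each of the numbers $\lambda_j$. The products below are defined in Section \ref{products}.

\begin{thm}\label{factor}
Let $f$ be an automorphism of a compact K\"ahler manifold $X$, and let $p\ge1$ be such that $\lambda_p>1$. There exist closed real $(1,1)$-currents $G_1,\dots,G_p$ with H\"older-continuous potentials such that the currents
$$R_0:=1,\qquad R_j:=G_j\wedge R_{j-1}$$
are positive, closed, of mass $1$, and satisfy $f^*(R_j)=d_jR_j$ for $1\le j\le p$.

Suppose that $f$ has simple action on cohomology, with largest degree $d_p$. Then $R_p=T_+$, and there exist further closed real $(1,1)$-currents $G_{p+1},\dots,G_k$ with H\"older-continuous potentials such that the currents $R_j:=G_j\wedge R_{j-1}$ are positive for $p<j\le k$ and
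$$\mu=R_k=G_k\wedge\dots\wedge G_1.$$
\end{thm}

The class of $G_j$ can be taken in the generalized eigenspace of $f^*$ for the eigenvalue $\lambda_j$ if $j\le p$, and for $\lambda_{k+p+1-j}$ if $j>p$. We do not claim that $G_j$ is positive, only that it is positive on $R_{j-1}$.

Products of this kind were obtained from partial Green functions for some classes of polynomial maps of $\mathbb C^k$, see \cite{GS02,DS04a}. In cohomology, our construction follows the quasi-nef sequences of Zhang \cite{Z09}, see also \cite{DS04b}. For projective manifolds, Xie computed the growth of the mixed degrees \cite{X24} and showed that the $\lambda_j$'s are eigenvalues of $f^*$ on divisor classes \cite{X25}. Green currents of every order $j\le p$ were first constructed in \cite{DS05}.

\medskip\noindent\textbf{Main idea.}
To a K\"ahler form $\Omega$ we attach the solution $u_\Omega$ of the Aubin--Yau equation $(\Omega+\ddc u)^k=e^u\omega^k$. We choose two forms $\Omega$ and $\Omega'$, made of pull-backs of $\omega$ and of large multiples of $\omega$, so that $\Omega'$ is essentially the pull-back of $\Omega$ by $f^n$. We then estimate $u_{\Omega'}-u_\Omega$ in two ways.

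The maximum principle bounds the $\mu$-average of this function from above in terms of the singular values of $Df^n$. The comparison principle bounds the function from below by the logarithm of the ratio of the volumes of $\Omega'$ and $\Omega$, which involves $d_s^n$. This second bound holds at typical points for a smooth measure close to $R_s\wedge\omega^{k-s}$, and the difficulty is to carry it over to $\mu$. Theorem \ref{factor} allows us to do so for functions whose $\ddc$ has bounded mass along $R_s$, see Proposition \ref{transfer}. A sharp form of the Schwarz lemma shows that $u_\Omega$ and $u_{\Omega'}$ have this property, however large the multiples of $\omega$ are, see Lemma \ref{schwarz}.

Ricci-flat metrics were used in a related context by Filip and Tosatti \cite{FT21} and by Jang \cite{J21}. Here no assumption is made on the canonical bundle of $X$.

\medskip\noindent\textbf{Outline of the paper.}
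Section \ref{prels} collects preliminary facts on currents and degrees. In Section \ref{green} we prove Theorem \ref{factor} and deduce from it the inequality that compares $\mu$ with smooth measures. Section \ref{KE} contains three estimates on the Aubin--Yau equation. Theorem \ref{main} and Corollary \ref{pinch} are proved in Section \ref{lyap}.

\medskip\noindent\textbf{Notations.}
We set $\ddc:=i\partial\bar\partial$ and $\omega_n:=(f^n)^*\omega$ for $n\in\Z$, and we normalize $\omega$ by $\int\omega^k=1$. The class of a closed current $S$ is denoted by $\{S\}$. The mass of a positive $(j,j)$-current $S$ is $\int S\wedge\omega^{k-j}$. The symbol $\lesssim$ denotes an inequality up to a multiplicative constant. We write $a_n\preceq b_n$ if $a_n\le C(1+n)^Cb_n$ for some constant $C$ independent of $n$.

\section{Preliminaries on currents}\label{prels}

\subsection{Products with currents of bidegree $(1,1)$}\label{products}

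A closed real $(1,1)$-current $G$ has \emph{continuous potentials} if $G=\theta+\ddc g$, where $\theta$ is a smooth closed real $(1,1)$-form and $g$ is a continuous function. It has \emph{H\"older-continuous potentials} if $g$ is H\"older-continuous. Given a positive closed $(j,j)$-current $R$ with $j<k$, we define
$$G\wedge R:=\theta\wedge R+\ddc(gR).$$
This is a closed current in the class $\{G\}\{R\}$. It does not depend on the choice of $\theta$ and $g$, since two choices of $g$ differ by a smooth function. The product is linear in $G$ and commutes with the pull-back by automorphisms.

The next lemma is a version of the Chern--Levine--Nirenberg inequality.

\begin{lm}\label{cln}
Let $G=\theta+\ddc g$ and $R$ be as above. Let $\eta$ be a K\"ahler form with $\theta\le\eta$, and let $\Psi$ be a product of $k-j-1$ K\"ahler forms. Let $w\ge0$ be a smooth function with $\ddc w\ge-\Gamma$, where $\Gamma$ is a smooth positive closed $(1,1)$-form. Then
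$$\int w\,G\wedge R\wedge\Psi\le\int w\,\eta\wedge R\wedge\Psi+2\|g\|_\infty\int\Gamma\wedge R\wedge\Psi.$$
In particular, for a constant $C$ depending only on $G$, we have
\begin{equation}\label{mass}
\int G\wedge R\wedge\Psi\le C\int\omega\wedge R\wedge\Psi.
\end{equation}
\end{lm}

\begin{proof}
The left hand side of the first inequality equals $\int w\,\theta\wedge R\wedge\Psi+\int g\,\ddc w\wedge R\wedge\Psi$. Write $\ddc w=(\ddc w+\Gamma)-\Gamma$. The products of $\ddc w+\Gamma$ and of $\Gamma$ with $R\wedge\Psi$ are positive measures of the same mass, and the first inequality follows. For \eqref{mass}, take $w=1$, $\Gamma=0$ and $\eta=C\omega$.
\end{proof}

\subsection{Mixed degrees}\label{mixed}

We need one upper bound and one lower bound on intersection numbers. Similar estimates can be found in \cite{dT08,X24}.

\begin{lm}\label{degrees}
Let $R$ be a positive closed $(j,j)$-current with $f^*(R)=d_jR$, and let $q\le k-j$. For all integers $n\ge n_1\ge\dots\ge n_q\ge0$ we have
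$$\int R\wedge\omega_{n_1}\wedge\dots\wedge\omega_{n_q}\wedge\omega^{k-j-q}\preceq\lambda_{j+1}^{n_1}\cdots\lambda_{j+q}^{n_q}.$$
Moreover, $d_q^n\lesssim\int\omega_n^q\wedge\omega^{k-q}\preceq d_q^n$ for every $0\le q\le k$.
\end{lm}

\begin{proof}
Set $c(n_1,\dots,n_q):=\{R\}\{\omega_{n_1}\}\cdots\{\omega_{n_q}\}$. We have
$$c(n_1,\dots,n_q)=d_j^{-n_q}(f^{n_q})^*\big(c(n_1-n_q,\dots,n_{q-1}-n_q)\{\omega\}\big).$$
The norm of $(f^{n_q})^*$ on $H^{j+q,j+q}(X,\R)$ is $\preceq d_{j+q}^{n_q}$. By induction on $q$, we get
$$\|c(n_1,\dots,n_q)\|\preceq(d_{j+q}/d_j)^{n_q}\prod_{i<q}\lambda_{j+i}^{n_i-n_q}=\prod_{i\le q}\lambda_{j+i}^{n_i}.$$
This gives the two upper bounds. Every smooth real $(q,q)$-form lies between $-C\omega^q$ and $C\omega^q$ for some $C$. Hence the norm of $(f^n)^*$ on $H^{q,q}(X,\R)$ is $\lesssim\int\omega_n^q\wedge\omega^{k-q}$. This norm is at least $d_q^n$, which gives the lower bound.
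\end{proof}

\begin{lm}\label{hodge}
Let $\Theta$ be a limit of products of $k-2$ K\"ahler classes, and let $\alpha,\beta,\gamma$ be K\"ahler classes. Then
$$(\Theta\alpha\gamma)(\Theta\beta^2)\le2(\Theta\alpha\beta)(\Theta\beta\gamma).$$
\end{lm}

\begin{proof}
By continuity we may assume that $\Theta$ is a product of K\"ahler classes. By the mixed Hodge--Riemann relations \cite{G90,DN06}, the form $Q(x,y):=\Theta xy$ on $H^{1,1}(X,\R)$ is negative definite on the orthogonal complement of $\beta$. Assume that $Q(\beta,\beta)=1$, and write $\alpha=a\beta+\alpha'$ and $\gamma=c\beta+\gamma'$ with $\alpha',\gamma'$ orthogonal to $\beta$. We have $a,c>0$. Since $Q(\alpha,\alpha)$ and $Q(\gamma,\gamma)$ are positive, the Cauchy--Schwarz inequality gives $|Q(\alpha',\gamma')|\le ac$. Therefore $Q(\alpha,\gamma)\le2ac$.
\end{proof}

\subsection{Green currents and Green measure}\label{known}

Suppose that $f$ has simple action on cohomology. Then so does $f^{-1}$, with $d_s(f^{-1})=d_{k-s}$. We normalize $T_+$ to have mass $1$, and $T_-$ so that $\mu=T_+\wedge T_-$ is a probability measure. We will use the following results of Dinh and Sibony \cite[Sections 3.3 and 4]{DS10}, see also \cite[Lemma 4.1]{V25}.

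\begin{prop}\label{DS}
Let $f$ have simple action on cohomology.
\begin{enumerate}[label=(\roman*)]
\item We have $f^*(T_+)=d_pT_+$, and $T_+$ is the only positive closed current in its class.
\item For every smooth closed real $(k-p,k-p)$-form $\alpha$, the measures $T_+\wedge d_p^{-n}(f^n)_*(\alpha)$ converge to a multiple of $\mu$.
\item The measure $\mu$ is invariant and mixing, it has entropy $\log d_p$, and $\chi_p>0>\chi_{p+1}$.
\end{enumerate}
\end{prop}

Item (ii) is the convergence of $d_p^{-n}(f^n)_*(\alpha)$ towards a multiple of $T_-$, combined with the continuity of the super-potentials of $T_+$. The last assertion of (iii) relies on \cite{dT08}.

\section{Factorization of Green currents}\label{green}

We first construct the currents $G_j$, one at a time. We then use them to compare $\mu$ with smooth measures.

\subsection{The inductive step}\label{step}

In this subsection $h$ denotes either $f$ or $f^{-1}$, and $\eta_n:=(h^n)^*\omega$ for $n\in\Z$.

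\begin{defn}\label{type}
A non-zero positive closed $(j,j)$-current $R$ is \emph{of type $(a;r_1,\dots,r_{k-j})$ for $h$}, where $a$ and the $r_i$'s are positive numbers, if
\begin{enumerate}[label=(\roman*)]
\item $h^*(R)=aR$;
\item $\{R\}$ is a limit of products of $j$ K\"ahler classes;
\item the numbers $m_q(n):=\int R\wedge\eta_n^q\wedge\omega^{k-j-q}$ satisfy $m_q(n)^{1/n}\to r_1\cdots r_q$ as $n\to+\infty$, for every $1\le q\le k-j$.
\end{enumerate}
\end{defn}

\begin{prop}\label{induction}
Let $R$ be of type $(a;r_1,\dots,r_{k-j})$ for $h$, with $j<k$ and $r_1>1$. There exists a closed real $(1,1)$-current $G$ with H\"older-continuous potentials such that $R':=G\wedge R$ is a positive closed current of mass $1$ and of type $(ar_1;r_2,\dots,r_{k-j})$ for $h$. The class of $G$ belongs to the generalized eigenspace of $h^*$ for the eigenvalue $r_1$.
\end{prop}

\begin{proof}
The proof has three steps. The first one is classical, see \cite{C01,DS05}.

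\smallskip
\textbf{Step 1}: potentials for the expanded classes.

Let $H\simeq H^{1,1}(X,\R)$ be the space of real $(1,1)$-forms which are harmonic for $\omega$. It contains $\omega$. By the $\ddc$-lemma, there are linear maps $L:H\to H$ and $\xi:H\to\cC^\infty(X)$ such that $h^*\alpha=L\alpha+\ddc\xi(\alpha)$. By induction,
\begin{equation}\label{iterate}
(h^n)^*\alpha=L^n\alpha+\ddc\sum_{i=0}^{n-1}\xi(L^{n-1-i}\alpha)\circ h^i.
\end{equation}
Write $H=H_+\oplus H_0$, where $H_+$ and $H_0$ are the invariant subspaces associated with the eigenvalues of $L$ of modulus $>1$ and $\le1$, respectively. For $\alpha\in H_+$, set
$$g_\alpha:=\sum_{i\ge0}\xi(L^{-1-i}\alpha)\circ h^i\qquad\text{and}\qquad G(\alpha):=\alpha+\ddc g_\alpha.$$
The $\cC^1$-norm of $\xi(L^{-1-i}\alpha)$ decreases exponentially, and the Lipschitz constant of $h^i$ grows at most exponentially. So the series converges in a H\"older space of sufficiently small exponent. The map $\alpha\mapsto G(\alpha)$ is linear, and $h^*G(\alpha)=G(L\alpha)$.

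Write $\omega=\alpha_++\alpha_0$ with $\alpha_+\in H_+$ and $\alpha_0\in H_0$. Since $\alpha_+=G(\alpha_+)-\ddc g_{\alpha_+}$, formula \eqref{iterate} applied to $\alpha_0$ gives, for $n\ge0$,
\begin{equation}\label{decomp}
\eta_n=G(L^n\alpha_+)+L^n\alpha_0+\ddc v_n,\qquad\text{with}\quad\|L^n\alpha_0\|+\|v_n\|_\infty\preceq1.
\end{equation}

\smallskip
\textbf{Step 2}: construction of $R'$.

For $z>r_1$, consider the positive closed current
$$S_z:=\sum_{n\ge0}z^{-n}\eta_n\wedge R,\qquad\text{of mass}\quad m(z)=\sum_{n\ge0}z^{-n}m_1(n)<+\infty.$$
The number $m_1(n)$ is a matrix coefficient of $L^n$. Hence $\sum m_1(n)\zeta^n$ is a rational function of $\zeta$, and it has a pole on its circle of convergence $|\zeta|=1/r_1$. As the coefficients are positive, $m(z)\to+\infty$ when $z$ decreases to $r_1$. Let $R'$ be a limit value of $S_z/m(z)$. It is a positive closed current of mass $1$. From
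$$h^*(S_z)=az(S_z-\omega\wedge R)$$
we get $h^*(R')=ar_1R'$. The partial sums of $\sum z^{-n}\eta_n$ are K\"ahler forms, so there are K\"ahler classes $\kappa_i$ such that
\begin{equation}\label{kappa}
\kappa_i\{R\}\to\{R'\}.
\end{equation}
In particular, $\{R'\}$ is a limit of products of $j+1$ K\"ahler classes.

Let $\mathcal V$ be the finite-dimensional space of the currents $G(\alpha)\wedge R$ with $\alpha\in H_+$. Since $r_1>1$, it follows from \eqref{decomp} that $S_z$ is the sum of an element of $\mathcal V$ and of a current whose norm in the dual of $\cC^2$ is bounded independently of $z$. Dividing by $m(z)$, we obtain $R'\in\mathcal V$, that is, $R'=G(\theta)\wedge R$ for some $\theta\in H_+$. The map $\alpha\mapsto G(\alpha)\wedge R$ intertwines $L$ and $a^{-1}h^*$. So we can replace $\theta$ with its component in the generalized eigenspace of $r_1$. We set $G:=G(\theta)$.

\smallskip
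\textbf{Step 3}: the type of $R'$.

For $0\le q\le k-j-1$, set $m'_q(n):=\int R'\wedge\eta_n^q\wedge\omega^{k-j-1-q}$. We use in turn the invariance of $R'$, inequality \eqref{mass} and the invariance of $R$, and we get
\begin{align*}
m'_q(n)&=(ar_1)^{-n}\int R'\wedge\omega^q\wedge\eta_{-n}^{k-j-1-q}\\
&\lesssim(ar_1)^{-n}\int R\wedge\omega^{q+1}\wedge\eta_{-n}^{k-j-1-q}=r_1^{-n}m_{q+1}(n).
\end{align*}
For the lower bound, take $q\ge1$ and apply Lemma \ref{hodge} with
$$\Theta=\{R\}\{\eta_n\}^{q-1}\{\omega\}^{k-j-1-q},\qquad\alpha=\kappa_i,\qquad\beta=\{\eta_n\},\qquad\gamma=\{\omega\}.$$
Letting $i\to+\infty$ and using \eqref{kappa}, we obtain $m'_{q-1}(n)\,m_{q+1}(n)\le2\,m'_q(n)\,m_q(n)$. Since $m'_0(n)=1$, it follows that
$$m'_q(n)\ge2^{-q}\,m_{q+1}(n)/m_1(n).$$
The two bounds show that $m'_q(n)^{1/n}\to r_2\cdots r_{q+1}$, as required.
\end{proof}

\subsection{Construction of the factors}\label{factors}

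\begin{proof}[Proof of Theorem \ref{factor}]
By Lemma \ref{degrees}, the current $R_0=1$ is of type $(1;\lambda_1,\dots,\lambda_k)$ for $f$. Since $\lambda_1\ge\dots\ge\lambda_p>1$, we can apply Proposition \ref{induction} $p$ times. We obtain $G_1,\dots,G_p$ such that $R_j$ has mass $1$ and is of type $(d_j;\lambda_{j+1},\dots,\lambda_k)$ for $f$. This proves the first assertion.

Suppose now that the action on cohomology is simple. The classes $\{R_p\}$ and $\{T_+\}$ are eigenvectors for the simple eigenvalue $d_p$, and both currents have mass $1$. So the classes are equal, and $R_p=T_+$ by Proposition \ref{DS} (i). For $1\le q\le k-p$ we have
$$\int T_+\wedge\omega_{-n}^q\wedge\omega^{k-p-q}=d_p^n\int T_+\wedge\omega^q\wedge\omega_n^{k-p-q}.$$
The $n$-th root of this quantity tends to $d_p\lambda_{p+1}\cdots\lambda_{k-q}=d_{k-q}=(\lambda_k\cdots\lambda_{k-q+1})^{-1}$. Therefore $T_+$ is of type $(d_p^{-1};\lambda_k^{-1},\dots,\lambda_{p+1}^{-1})$ for $f^{-1}$. The numbers $\lambda_k^{-1},\dots,\lambda_{p+1}^{-1}$ are all larger than $1$, so we can apply Proposition \ref{induction} $k-p$ more times. We obtain $G_{p+1},\dots,G_k$ and positive closed currents $R_{p+1},\dots,R_k$ of mass $1$. The last one is a probability measure, and it is invariant because $d_p\lambda_{p+1}\cdots\lambda_k=1$.

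It remains to show that $R_k=\mu$. Write $G_j=\theta_j+\ddc g_j$ and $\alpha:=\theta_{p+1}\wedge\dots\wedge\theta_k$. We have
$$R_k-T_+\wedge\alpha=\sum_{j=p+1}^k\ddc(g_jR_{j-1})\wedge\theta_{j+1}\wedge\dots\wedge\theta_k.$$
Let $\varphi$ be a smooth real function. The form $\ddc(\varphi\circ f^n)$ lies between $-C\omega_n$ and $C\omega_n$, and each $\theta_j$ lies between $-C\omega$ and $C\omega$, with $C$ independent of $n$. By \eqref{mass} and Lemma \ref{degrees},
$$|\langle R_k-T_+\wedge\alpha,\varphi\circ f^n\rangle|\lesssim\sum_{j=p+1}^k\int R_{j-1}\wedge\omega_n\wedge\omega^{k-j}\lesssim\int T_+\wedge\omega_n\wedge\omega^{k-p-1}\preceq\lambda_{p+1}^n.$$
As $\lambda_{p+1}<1$ and $R_k$ is invariant, we deduce that
$$\langle R_k,\varphi\rangle=\lim_{n\to+\infty}\langle T_+\wedge\alpha,\varphi\circ f^n\rangle=\lim_{n\to+\infty}\langle T_+\wedge d_p^{-n}(f^n)_*(\alpha),\varphi\rangle.$$
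By Proposition \ref{DS} (ii), $R_k$ is a multiple of $\mu$. Both are probability measures, so they coincide.
\end{proof}

\subsection{Comparison with smooth measures}\label{compare}

From now on, $f$ has simple action on cohomology. Let $1\le s\le p$ be such that $\lambda_s>\lambda_{s+1}$, and fix a number $\rho$ with
\begin{equation}\label{rho}
\max\{1,\lambda_{s+1}\}<\rho<\lambda_s.
\end{equation}
For $M\ge0$, define a K\"ahler form and a smooth positive measure by
\begin{equation}\label{AM}
A_M:=\sum_{l=0}^M\rho^{-l}\omega_l\qquad\text{and}\qquad\sigma_M:=d_s^{-M}\,\omega_M^s\wedge\omega^{k-s}.
\end{equation}
The mass of $A_M$ grows exponentially with $M$. Nevertheless, the constant in the following estimate does not depend on $M$.

\begin{prop}\label{transfer}
Let $w\ge0$ be a smooth function with $\ddc w\ge-\Gamma$, where $\Gamma$ is a smooth positive closed $(1,1)$-form cohomologous to $A_M$. Then
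$$\int w\,\di\mu\lesssim1+\int w\,\di\sigma_M,$$
where the implicit constant is independent of $w$, $\Gamma$ and $M$.
\end{prop}

\begin{proof}
We use the currents $G_j=\theta_j+\ddc g_j$ and $R_j$ of Theorem \ref{factor}, and we remove the factors $G_j$ one after the other.

\smallskip
\textbf{Step 1}: the factors $G_k,\dots,G_{s+1}$.

Set $J_j:=\int w\,R_j\wedge\omega^{k-j}$, so that $J_k=\int w\,\di\mu$. For $s<j\le k$, Lemma \ref{cln} gives
$$J_j\lesssim J_{j-1}+\int A_M\wedge R_{j-1}\wedge\omega^{k-j}.$$
By \eqref{mass}, the last integral is
$$\lesssim\int A_M\wedge R_s\wedge\omega^{k-s-1}=\sum_{l=0}^M\rho^{-l}\int R_s\wedge\omega_l\wedge\omega^{k-s-1}.$$
The $l$-th term of this sum is $\preceq(\lambda_{s+1}/\rho)^l$ by Lemma \ref{degrees}. By \eqref{rho}, the sum is bounded independently of $M$. Hence $J_k\lesssim1+J_s$.

\smallskip
\textbf{Step 2}: the factors $G_s,\dots,G_1$.

For $0\le j\le s$, set
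$$I_j:=(d_j/d_s)^M\int w\,R_j\wedge\omega_M^{s-j}\wedge\omega^{k-s}.$$
We have $I_s=J_s$ and $I_0=\int w\,\di\sigma_M$. Take $1\le j\le s$. The invariance of $R_j$ and $R_{j-1}$ gives
$$d_j^MR_j=d_{j-1}^M\big((f^M)^*\theta_j+\ddc(g_j\circ f^M)\big)\wedge R_{j-1}.$$
Here $(f^M)^*\theta_j\le C\omega_M$ with $C$ independent of $M$, and $\|g_j\circ f^M\|_\infty=\|g_j\|_\infty$. So Lemma \ref{cln} gives
$$I_j\lesssim I_{j-1}+(d_{j-1}/d_s)^M\int A_M\wedge R_{j-1}\wedge\omega_M^{s-j}\wedge\omega^{k-s}.$$
By Lemma \ref{degrees} and \eqref{rho}, the last term is
$$\preceq(d_{j-1}/d_s)^M(\lambda_j\cdots\lambda_{s-1})^M\sum_{l=0}^M(\lambda_s/\rho)^l\lesssim\lambda_s^{-M}(\lambda_s/\rho)^M=\rho^{-M}.$$
Since $\rho>1$, this term is bounded. Hence $I_s\lesssim1+I_0$, and the proposition follows from Step 1.
\end{proof}

\section{Twisted K\"ahler--Einstein metrics}\label{KE}

By the theorem of Aubin and Yau \cite{A78,Y78a}, for every K\"ahler form $\Omega$ on $X$ there is a unique smooth real function $u_\Omega$ such that
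\begin{equation}\label{AY}
\beta_\Omega:=\Omega+\ddc u_\Omega>0\qquad\text{and}\qquad\beta_\Omega^k=e^{u_\Omega}\omega^k.
\end{equation}
The metric $\beta_\Omega$ satisfies the twisted K\"ahler--Einstein equation
\begin{equation}\label{ricci}
\Ric(\beta_\Omega)=-\beta_\Omega+\Omega+\Ric(\omega).
\end{equation}
In this section we prove three estimates on $u_\Omega$.

The first one is the Schwarz lemma of Chern, Lu and Yau, see \cite{Y78b}, applied to the largest eigenvalue instead of the trace. What matters for us is that the coefficient of $t$ in the conclusion is exactly $1$.

\begin{lm}\label{schwarz}
There is a constant $K>0$, depending only on $(X,\omega)$, such that $\beta_\Omega\ge(t-K)\omega$ whenever $\Omega\ge t\omega$. In particular, if $\Omega=A+t\omega$ with $A$ positive and $t>0$, then
$$\ddc u_\Omega\ge-A-K\omega.$$
\end{lm}

\begin{proof}
Choose $K_1>0$ such that $\Ric(\omega)\ge-K_1\omega$. The curvature of $\omega$ is bounded, so there is also $K_2>0$ such that $\ddc\log|v|_\omega^2\ge-K_2\omega$ for every local non-vanishing holomorphic vector field $v$.

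Write $\beta:=\beta_\Omega$. Let $a$ be the maximum of $|v|^2_\omega/|v|^2_\beta$ over all non-zero tangent vectors $v$, and let it be attained at a vector $v_0$ tangent at a point $x_0$. Choose holomorphic coordinates near $x_0$ such that the matrix $(\beta_{i\bar j})$ is the identity at $x_0$, its first derivatives vanish at $x_0$, and $\partial/\partial z_1$ is parallel to $v_0$ at $x_0$. The function $\log\omega_{1\bar1}-\log\beta_{1\bar1}$ has a local maximum at $x_0$, where $\omega_{1\bar1}=a$ and $\omega_{i\bar i}\le a$ for every $i$. At this point we have
$$\sum_i\partial_i\partial_{\bar i}\log\omega_{1\bar1}\ge-kK_2a.$$
As $\beta$ is K\"ahler, we also have at $x_0$
$$\sum_i\partial_i\partial_{\bar i}\log\beta_{1\bar1}=\sum_i\partial_1\partial_{\bar1}\beta_{i\bar i}=-\Ric(\beta)_{1\bar1}\le1-(t-K_1)a,$$
where the inequality comes from \eqref{ricci}. At a local maximum, the first sum is at most the second one. This gives $(t-K_1-kK_2)a\le1$. Since $\omega\le a\beta$ on $X$, the lemma holds with $K:=K_1+kK_2$.
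\end{proof}

The second estimate says that $u_{\Omega'}-u_\Omega$ is seldom much smaller than the logarithm of the ratio of the volumes.

\begin{lm}\label{sublevel}
Let $\Omega$ and $\Omega'$ be K\"ahler forms with $2\Omega\le\Omega'$. For every $y\in\R$ we have
$$\int_{\{u_{\Omega'}-u_\Omega<y\}}(\Omega')^k\le2^ke^y\int_X\Omega^k.$$
\end{lm}

\begin{proof}
Write $u:=u_\Omega$, $u':=u_{\Omega'}$ and $E:=\{u'<u+y\}$. We have $\Omega'+\ddc u\ge\Omega'-\Omega\ge\Omega'/2$. So both $u'$ and $u+y$ are $\Omega'$-plurisubharmonic, and the comparison principle, see for instance \cite{GZ17}, gives
$$2^{-k}\int_E(\Omega')^k\le\int_E(\Omega'+\ddc u)^k\le\int_E(\Omega'+\ddc u')^k=\int_Ee^{u'}\omega^k\le e^y\int_Xe^u\omega^k.$$
By \eqref{AY}, the last integral equals $\int_X\Omega^k$.
\end{proof}

The third estimate describes the effect of an automorphism.

\begin{lm}\label{pullback}
Let $h$ be an automorphism of $X$, and take $t\ge2K$ and $\Lambda>0$. Set
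$$\Phi:=\log\frac{\big(h^*\omega+(\Lambda/t)\omega\big)^k}{\omega^k}.$$
Let $\Omega$ and $\Omega'$ be K\"ahler forms with $\Omega\ge t\omega$ and $\Omega'+\ddc\Phi\le h^*\Omega+2\Lambda\omega$. Then
$$u_{\Omega'}\le u_\Omega\circ h+\Phi+k\log4.$$
\end{lm}

\begin{proof}
Set $\gamma:=h^*\beta_\Omega$. We have $\gamma^k=e^{u_\Omega\circ h}(h^*\omega)^k$, and $\gamma\ge\frac t2h^*\omega$ by Lemma \ref{schwarz}. By the min-max principle, the eigenvalues of $\omega$ with respect to $\gamma$ are at most those with respect to $\frac t2h^*\omega$. Therefore
$$\frac{(\gamma+2\Lambda\omega)^k}{\gamma^k}\le\frac{\big(h^*\omega+4(\Lambda/t)\omega\big)^k}{(h^*\omega)^k}\le4^ke^\Phi\frac{\omega^k}{(h^*\omega)^k}.$$
Let $x_0$ be a point where $u_{\Omega'}-u_\Omega\circ h-\Phi$ attains its maximum. At $x_0$ we have
$$0<\beta_{\Omega'}\le\Omega'+\ddc\Phi+\ddc(u_\Omega\circ h)\le\gamma+2\Lambda\omega,$$
and hence $e^{u_{\Omega'}}\omega^k\le(\gamma+2\Lambda\omega)^k\le4^ke^{u_\Omega\circ h+\Phi}\omega^k$. So the maximum is at most $k\log4$.
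\end{proof}

\section{Lyapunov exponents}\label{lyap}

Theorem \ref{main} will follow from the next proposition, where $x^+:=\max\{x,0\}$.

\begin{prop}\label{key}
Let $f$ have simple action on cohomology, and let $1\le s\le p$ be such that $\lambda_s>\lambda_{s+1}$. For every $\tau>0$ we have
\begin{equation}\label{legendre}
\sum_{j=1}^k(2\chi_j-\tau)^+\ge\log d_s-s\tau.
\end{equation}
\end{prop}

\begin{proof}
Fix $\rho$ as in \eqref{rho}, and recall the definitions \eqref{AM}. Given a large integer $n$, set
$$N:=n^3,\qquad M:=N+n,\qquad t:=e^{n^2},\qquad\Lambda:=e^{n\tau}t.$$
Consider the K\"ahler forms
$$\Omega:=\rho^{-n}A_N+t\omega\qquad\text{and}\qquad\Omega':=A_M+\Lambda\omega,$$
and write $u:=u_\Omega$ and $u':=u_{\Omega'}$. Since $\rho>1$ and $\tau>0$, we have $2\Omega\le\Omega'$ for $n$ large. Define also
$$\Phi_n:=\log\frac{(\omega_n+e^{n\tau}\omega)^k}{\omega^k}.$$
All the constants below are independent of $n$. Note that a polynomial factor in $N$ or $M$ is also a polynomial factor in $n$.

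\smallskip
\textbf{Step 1}: for $n$ large we have
\begin{equation}\label{upper}
\int(u'-u)\,\di\mu\le\int\Phi_n\,\di\mu+k\log4.
\end{equation}

Since $(f^n)^*\Omega=\sum_{l=n}^M\rho^{-l}\omega_l+t\omega_n$, we have
$$\Omega'\le(f^n)^*\Omega+A_{n-1}+\Lambda\omega.$$
In a fixed finite atlas, the derivatives of $f^n$ of order at most $3$ grow at most exponentially with $n$. As $\omega_n+e^{n\tau}\omega\ge\omega$, the same is true for the $\cC^2$-norm of $\Phi_n$. So there is a constant $C$ such that $A_{n-1}+\ddc\Phi_n\le e^{Cn}\omega$, and this is at most $\Lambda\omega$ for $n$ large. We can then apply Lemma \ref{pullback} with $h=f^n$, and we get
$$u'\le u\circ f^n+\Phi_n+k\log4.$$
Inequality \eqref{upper} follows from the invariance of $\mu$.

\smallskip
\textbf{Step 2}: set $D:=d_s/\rho^s$, $W:=D^M\Lambda^{k-s}$ and $b:=\log\big(W/\int\Omega^k\big)$. Then
\begin{equation}\label{volumes}
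b\ge n\log d_s+(k-s)n\tau-O(\log n).
\end{equation}

We expand $A_N^q$ and apply Lemma \ref{degrees} with $R=1$ to each of the $(N+1)^q$ terms. This gives
$$\int A_N^q\wedge\omega^{k-q}\preceq\prod_{i=1}^q\max\{1,\lambda_i/\rho\}^N.$$
By \eqref{rho}, the right hand side equals $D^N$ if $q\ge s$, and it is at most $D^N(\rho/\lambda_s)^{N(s-q)}$ if $q<s$. On the other hand,
$$\int\Omega^k=t^{k-s}\rho^{-ns}\sum_{q=0}^k\binom kq(t\rho^n)^{s-q}\int A_N^q\wedge\omega^{k-q}.$$
For $n$ large we have $1\le t\rho^n\le(\lambda_s/\rho)^N$, so every term of the last sum is $\preceq D^N$. Hence
$$\int\Omega^k\preceq t^{k-s}\rho^{-ns}D^N.$$
Since $D^{M-N}\rho^{ns}=d_s^n$ and $\Lambda/t=e^{n\tau}$, this proves \eqref{volumes}.

\smallskip
\textbf{Step 3}: we have
\begin{equation}\label{lower}
\int(u'-u)\,\di\mu\ge b-O(\log n).
\end{equation}

Set $\psi:=b-(u'-u)$ and $w:=\log(1+e^\psi)$. The function $w$ is smooth and positive, and $w\ge\psi$. So it is enough to show that $\int w\,\di\mu=O(\log n)$.

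We first integrate $w$ against $\sigma_M$. We have
$$(\Omega')^k\ge(\rho^{-M}\omega_M)^s\wedge(\Lambda\omega)^{k-s}=W\sigma_M.$$
By Lemma \ref{sublevel} and the definition of $b$, it follows that
$$\sigma_M(\{\psi>y\})\le2^ke^{-y}\qquad\text{for every }y\in\R.$$
Moreover, the mass $m$ of $\sigma_M$ satisfies $m\preceq1$ by Lemma \ref{degrees}. Splitting the integral at $y=-\log(1+m)$ and at $y=0$, we obtain
\begin{equation}\label{sigma}
\int w\,\di\sigma_M=\int_\R\sigma_M(\{\psi>y\})\frac{e^y}{1+e^y}\,\di y\le1+2^k\log(1+m)+2^k=O(\log n).
\end{equation}

We now bound $\ddc w$. Both $\rho^{-n}A_N$ and $\omega$ are at most $A_M$. So Lemma \ref{schwarz} shows that $\ddc u$ and $\ddc u'$ are at least $-(K+1)A_M$. The same lower bound then holds for $\ddc\log(e^{u'}+e^{u+b})$. Since $w=\log(e^{u'}+e^{u+b})-u'$, we get
$$\ddc w\ge-\Gamma,\qquad\text{where}\quad\Gamma:=(K+1)A_M+\ddc u'.$$
The form $\Gamma$ is smooth, positive, closed and cohomologous to $(K+1)A_M$. Proposition \ref{transfer}, applied to $w/(K+1)$, and \eqref{sigma} give $\int w\,\di\mu=O(\log n)$. This proves \eqref{lower}.

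\smallskip
\textbf{Step 4}: conclusion.

From \eqref{upper}, \eqref{volumes} and \eqref{lower} we get
\begin{equation}\label{final}
\frac1n\int\Phi_n\,\di\mu\ge\log d_s+(k-s)\tau-O\left(\frac{\log n}n\right).
\end{equation}
Let $a_1(n,x)\ge\dots\ge a_k(n,x)$ be the singular values of $D_xf^n$ with respect to $\omega$. Then
$$\Phi_n(x)=\sum_{j=1}^k\log\big(a_j(n,x)^2+e^{n\tau}\big).$$
The functions $\frac1n\log a_j(n,\cdot)$ are uniformly bounded. By Oseledets' theorem and the ergodicity of $\mu$, they converge to $\chi_j$ almost everywhere. So the left hand side of \eqref{final} tends to $\sum_j\max\{2\chi_j,\tau\}$. Subtracting $k\tau$ from both sides, we obtain \eqref{legendre}.
\end{proof}

We can now prove the results on Lyapunov exponents stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal S$ be the set consisting of $0$ and of the integers $1\le s\le p$ with $\lambda_s>\lambda_{s+1}$. It contains $p$. Inequality \eqref{legendre} holds for every $s\in\mathcal S$, since it is trivial for $s=0$. Its left hand side does not depend on $s$, and its right hand side is an affine function of $s$ between two consecutive elements of $\mathcal S$. Hence \eqref{legendre} holds for every $0\le s\le p$ and every $\tau>0$.

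Fix $1\le s\le p$ and choose $\tau:=2\chi_s$, which is positive by Proposition \ref{DS} (iii). The left hand side of \eqref{legendre} is then $2(\chi_1+\dots+\chi_s)-s\tau$, and we get \eqref{main+}.

The automorphism $f^{-1}$ has simple action on cohomology and the same Green measure. Its exponents are $-\chi_k\ge\dots\ge-\chi_1$, and its dynamical degree of order $k-s$ is $d_s$. Applying \eqref{main+} to $f^{-1}$, we get \eqref{main-}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pinch}]
For $0\le s\le p$, set $\Delta_s:=\chi_1+\dots+\chi_s-\frac12\log d_s$. We have $\Delta_s\ge0$ by Theorem \ref{main}.

Suppose that $s<p$, and that either $s=0$ or $\chi_s>\chi_{s+1}$. De Th\'elin's inequality \cite[Th\'eor\`eme 1]{dT08} states that the entropy of $\mu$ is at most $\max_{q\le s}\log d_q+2(\chi_{s+1}^++\dots+\chi_k^+)$. Since this entropy is $\log d_p$, we get $\Delta_s\le\Delta_p$. On any interval where $s\mapsto\chi_1+\dots+\chi_s$ is affine, the function $s\mapsto\Delta_s$ is convex. So $\Delta_s\le\Delta_p$ holds for every $0\le s\le p$. It follows that
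$$\left|\chi_j-\tfrac12\log\lambda_j\right|=|\Delta_j-\Delta_{j-1}|\le\Delta_p\qquad\text{for every }1\le j\le p.$$
The same argument for $f^{-1}$ gives
$$\left|\chi_j-\tfrac12\log\lambda_j\right|\le-(\chi_{p+1}+\dots+\chi_k)-\tfrac12\log d_p\qquad\text{for every }p<j\le k.$$
If $\mu$ is absolutely continuous, Pesin's entropy formula \cite{P77}, applied to $f$ and to $f^{-1}$, shows that both right hand sides vanish.
\end{proof}

\begin{rmk}
Theorem \ref{main} and \cite{dT08} give the individual bounds $|\chi_j|\ge\frac12|\log\lambda_j|$ for $j\in\{1,p,p+1,k\}$. These cover all the exponents when $k\le3$, and when $k=4$ and $p=2$. We do not know whether the individual bounds hold for the remaining indices.
\end{rmk}

\end{document}
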